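\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\def\newop#1{\expandafter\gdef\csname #1\endcsname{\operatorname{#1}}}
\newop{Gal}\newop{Sel}\newop{GL}\newop{SL}\newop{GSp}\newop{Sp}\newop{SO}
\newop{End}\newop{Aut}\newop{Sym}\newop{Spec}\newop{Fr}\newop{St}\newop{tr}
\newop{ad}\newop{rk}\newop{Ind}\newop{Res}
\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\F{\mathbb F}\def\T{\mathbb T}
\def\cO{\mathcal O}\def\X{\mathcal X}\def\cG{\mathcal G}\def\cH{\mathcal H}
\def\cW{\mathcal W}\def\cY{\mathcal Y}\def\bH{\mathbf H}
\def\g{\mathfrak g}\def\m{\mathfrak m}\def\p{\mathfrak p}
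\def\fu{\mathfrak u}\def\fn{\mathfrak n}\def\fl{\mathfrak l}\def\fb{\mathfrak b}
\def\eps{\epsilon}\def\Nq{\mathbf Nq}

\begin{document}

\title[The 2-parity conjecture]{The 2-parity conjecture for abelian varieties with ordinary reduction at 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the 2-parity conjecture for principally polarised abelian varieties of any dimension with ordinary semistable reduction above 2, over every number field that is totally real, CM, or of odd discriminant. Nothing is assumed about the Tate--Shafarevich group, the Galois image or the reduction at odd primes.

The proof approximates the Tate module by a Galois representation of regular weight and large image, and shows that this representation is potentially automorphic. The parity of its Selmer rank is then deduced from Arthur's multiplicity formula for definite orthogonal groups.
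\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The theorem of this paper is about abelian varieties, and its proof is about automorphic forms. Betts and Dokchitser \cite{BD} determined how the Tamagawa numbers of a semistable abelian variety change, up to squares, in field extensions. Their aim was the parity of $2^\infty$-Selmer ranks, and they settled it for the Artin twists that Brauer relations can detect. These twists all have even dimension. The basic case, that of the abelian variety itself, is therefore out of reach of the method, and it remains a hypothesis in their applications. This is the case that we treat.

A general abelian variety is not known to be automorphic, even potentially. However, the parity conjecture is insensitive to small $2$-adic perturbations of the Tate module, and a suitable perturbation turns out to be potentially automorphic.

\subsection{The 2-parity conjecture}

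For an abelian variety $A$ over a number field $K$, let $\X_2(A/K)$ be the dual of its $2^\infty$-Selmer group, tensored with $\Q_2$, and let $w(A/K)$ be its global root number. The 2-parity conjecture asserts that
$$
 (-1)^{\dim\X_2(A/K)}=w(A/K).
$$
We say that the reduction at a place is {\em ordinary semistable} if the identity component of the special fibre of the N\'eron model is an extension of an ordinary abelian variety by a torus. This includes good ordinary reduction and totally toric reduction.

\begin{theorem}\label{main}
Let $K$ be a number field, $F\subseteq K$ a totally real subfield, and $A/K$ a principally polarised abelian variety. Suppose that for every place $u\mid 2$ of $K$, lying over $v$ in $F$, the variety $A$ acquires ordinary semistable reduction over a finite extension of $K_u$ that is abelian over $F_v$. Then the 2-parity conjecture holds for $A/K$.

In particular it holds if $A$ has ordinary semistable reduction above 2 and $K$ either has odd discriminant or is an abelian extension of a totally real field.
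\end{theorem}

\begin{corollary}
In the setting of Theorem \ref{main}, if the 2-primary part of the Tate--Shafarevich group of $A/K$ is finite, then $(-1)^{\rk A(K)}=w(A/K)$.
\end{corollary}

Theorem \ref{main} covers a totally real field together with all its quadratic extensions. This is the input required by part (3) of the theorem in \cite[\S1.3]{BD}, which now gives the following.

\begin{corollary}
Let $F$ be totally real. Let $A/F$ have ordinary semistable reduction above 2 and a principal polarisation induced by an $F$-rational divisor. Let $M/F$ be a Galois extension whose group has a normal 2-Sylow subgroup, and in which the primes of unstable reduction have cyclic decomposition groups. Then the 2-parity conjecture holds for $A$ over every intermediate field, and for the twists of $A$ by all orthogonal representations of $\Gal(M/F)$.
\end{corollary}

\begin{example}
Let $h\in\Z[x]$ be monic of degree $g+1$ with odd discriminant, and let $f\in\Z[x]$ have degree at most $2g+2$. Suppose that $y^2+h(x)y=f(x)$ has genus $g$. Modulo 2 this curve has at worst nodes. Its normalisation is an Artin--Schreier cover of the line with at most simple poles, so is ordinary. Hence the 2-parity conjecture holds for its Jacobian over $\Q$, and for every quadratic twist.
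\end{example}

The $p$-parity conjecture has mostly been studied for elliptic curves; see \cite{DD2,Ne}. In higher dimension there are results in the presence of a suitable isogeny \cite{CFKS}, for twists coming from Brauer relations \cite{DD1,BD}, and for hyperelliptic Jacobians after a quadratic extension \cite{Mor}. Dokchitser and Maistret \cite{DM} deduced the parity conjecture for semistable principally polarised surfaces from the finiteness of Tate--Shafarevich groups, under an ordinarity hypothesis at 2. Gehrunger \cite{Geh} has recently removed that hypothesis.

The paper \cite{Geh} also reports two results of OpenAI, the finiteness of Tate--Shafarevich groups and a rank formula, and an anonymous proposed proof of the functional equation for abelian varieties. If all three are confirmed, they give another route to parity statements. We know them only through that report and do not use them. Granting the finiteness alone, Theorem \ref{main} gives the parity conjecture for Mordell--Weil ranks in every dimension, under its hypothesis at 2.

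\begin{remark}
We do not prove the 2-parity conjecture in full. The method needs the Tate module to be triangular at the places of $F$ above 2, and this is the source of the conditions on the reduction and on $K$.
\end{remark}

\subsection{Automorphic setting}

Let $F$ be totally real, $\cO$ the ring of integers of a finite extension $E/\Q_2$, and $\eps$ the cyclotomic character. A {\em symplectic representation} is a continuous, finitely ramified $\rho:G_F\to\GSp_{2n}(\cO)$ with multiplier $\eps$. We write $V=E^{2n}$ for its space.

Call $\rho$ {\em regular ordinary} if at each $v\mid2$ it preserves a full symplectic flag, and inertia acts on the first $n$ graded pieces by $\theta_j\eps^{k_j}$, where the $\theta_j$ have finite order and the $k_j$ are integers with $k_j\ge k_{j+1}+2$ and $k_n\ge3$. These data may depend on $v$. Writing $V_v^+$ for the Lagrangian in the flag, put
$$
 \Sel(\rho(i))=\ker\Bigl(H^1(G_{F,S},V(i))\to\bigoplus_{v\mid2}H^1(F_v,(V/V_v^+)(i))\Bigr),
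$$
where $S$ contains the places above 2 and $\infty$ and the ramified places.

\begin{theorem}\label{autpar}
Let $n\equiv3\bmod4$, and let $\rho$ be a regular ordinary symplectic representation that becomes automorphic over a totally real Galois extension of $F$. Suppose that its image contains an open subgroup of $\Sp_{2n}(\cO)$, and that its monodromy operator has rank one at some odd place. Then $(-1)^{\dim\Sel(\rho)}=w(\rho)$.
\end{theorem}

This is proved in \S\ref{s:aut}. In \S\ref{s:def} we multiply $A$ by some elliptic curves and perturb the Tate module of the product to a regular ordinary $\rho$ with large image. Its potential automorphy is Theorem \ref{potaut}. The lemmas of \S\ref{s:ultra} then carry the conclusion back to $A$; this is done in \S\ref{s:end}.

Many of the ideas are borrowed. The constancy of parity in families is due to Nekov\'a\v r \cite{Ne}, and ultraprimes to Sweeting \cite{Sw}. The perturbation adapts Ramakrishna's method and the doubling method of Khare--Larsen--Ramakrishna \cite{KLR}; compare \cite{FKP}. Patching without residual hypotheses goes back to Pan and Newton--Thorne \cite{NT}, and Thorne \cite{Th2} has proved lifting theorems for $\GL_2$ from congruences modulo a high power of $p$. Hypergeometric families are used as in \cite{HST}. The construction of Selmer classes from non-tempered forms follows Skinner--Urban \cite{SU} and Bella\"iche--Chenevier \cite{BC}. Changing parity one prime at a time is familiar from the work of Bertolini--Darmon, Mazur--Rubin and W.~Zhang, and the commutative algebra in \S\ref{ss:par} is modelled on \cite{Br}.

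We rely on Arthur's classification \cite{Ar} and its extension to definite groups \cite{Ta}. The last outstanding inputs to that classification are supplied by the preprints \cite{AG,HD}.

\subsection{Notation}

We fix $\bar\Q_2\cong\mathbb C$, and use the following notation.

\smallskip
\begin{tabular}{ll}
$G_v$, $I_v$, $\Fr_v$ & decomposition group, inertia group, arithmetic Frobenius\\
$\sigma_v$, $\mathbf Nv$ & generator of tame inertia, size of the residue field\\
$N$ & monodromy operator of a local representation\\
$w(\rho)$, $w_v(\rho)$ & global and local root numbers\\
$\g$, $\g_\cO$ & Lie algebra of $\Sp(V)$, and its standard lattice\\
$\xi^2$ & the element $x\mapsto\langle\xi,x\rangle\xi$ of $\g$, for $\xi\in V$\\
$Z^1$, $h^i$ & space of 1-cocycles, dimension of $H^i$
\end{tabular}
\smallskip

\noindent We identify $\g$ with its dual by the trace form. ``Automorphic'' means attached to a regular algebraic, polarisable, cuspidal representation of a general linear group. Such representations are pure and satisfy local--global compatibility at all finite places \cite{Ca}.

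\section{Parity under approximation}\label{s:ultra}

In this section we set up a language for sequences of auxiliary primes, and show that the two sides of the parity conjecture are continuous along such sequences.

\subsection{Ultraprimes}\label{ss:ultra}

Fix a non-principal ultrafilter on the set of indices $a\in\mathbb N$. Limits in $a$, and the phrase ``almost all $a$'', refer to it. Let $\rho$ be unramified outside $S$. An {\em ultraprime} is a sequence $q=(q_a)$ of primes outside $S$. For a finite set $Q$ of ultraprimes and a representation $M$ built from $\rho$ and $\eps$, with lattice $M_\cO$, put
$$
 \bH^i(M)=E\otimes\varprojlim_j\,\lim_a H^i(G_{F,S\cup Q_a},M_\cO/2^j).
$$
Local groups $\bH^i(q,M)$ are defined in the same way. For fixed $j$ the finite groups here have bounded order. So Poitou--Tate duality and the Greenberg--Wiles formula pass to the limit; see \cite{Sw}.

Let $\Gamma_a$ be the largest quotient of $G_{F,S\cup Q_a}$ in which the kernel of the residual representation has pro-2 image. These groups have a bounded number of generators, so $\Gamma_a=\F/\mathcal N_a$ for one finitely generated profinite group $\F$. We take $\F$ to be the free product of a free group and the $G_v$ for $v\in S$. We arrange that $\rho$ pulls back to a fixed representation of $\F$, and that fixed generators map to $\Fr_{q_a}$ and $\sigma_{q_a}$. Set
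$$
 \Gamma=\F/\{\lim n_a: n_a\in\mathcal N_a\}.
$$
Then $\bH^1(M)=H^1(\Gamma,M)$, because $Z^1(\F,M_\cO/2^j)$ is finite.

Let $\gamma\in\Gamma$ satisfy $\eps(\gamma)=1$. By Chebotarev's theorem there is a new ultraprime $q$ with $\Fr_q=\gamma$ and
$$
 \Nq_a\equiv1,\qquad \rho(\Fr_{q_a})\equiv\rho(\gamma)\pmod{2^{2a}}.
$$
All our ultraprimes will be of this kind. In the limit $\Fr_q$ and $\sigma_q$ commute, and evaluation at them gives
$\bH^1(q,M)=M/(\Fr_q-1)M\oplus M^{\Fr_q}$.
We call $q$ {\em trivial} if $\rho(\gamma)=1$.

We write $P$ for the deformation ring of a residual pseudorepresentation, in the sense of Chenevier's determinants \cite{Ch}. It is Noetherian for all the groups that we use.

\subsection{Continuity of signs and of Selmer parities}

\begin{lemma}\label{locconst}
Let $v$ be an odd place at which $\rho$ is pure. Every symplectic representation of $G_v$ close enough to $\rho$ has $H^0(G_v,V)=H^2(G_v,\g)=0$, the same root number as $\rho$, and monodromy of the same Jordan type. If $\rho$ is absolutely irreducible, the root number and Jordan type are also constant on a Zariski neighbourhood of $\rho$ in the symplectic locus of $\Spec P[1/2]$.
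\end{lemma}

\begin{proof}
The two groups vanish for $\rho$ by purity, and their vanishing is an open condition. A pure representation is a smooth point of the local lifting space. So nearby points lie on the same unique component, and they have the same inertial type and monodromy \cite[Lemmas 1.3.2, 1.3.4]{BLGGT}. Once these are fixed, the root number is an algebraic function of Frobenius with values $\pm1$.

On the absolutely irreducible locus both invariants are constructible, by the monodromy theorem in families. A constructible set that misses a $2$-adic neighbourhood of a point does not have that point in its closure.
\end{proof}

Suppose now that $H^0(F,V)=0$. Suppose also that we are given $G_v$-stable Lagrangians $V_v^+$ for $v$ in a set $\Sigma\subseteq S$ of finite places containing those above 2, and that $H^0(G_v,V)=0$ at the other finite places of $S$. Put
$$
 h(\rho)=\dim\ker\Bigl(H^1(G_{F,S},V)\to\bigoplus_{v\in\Sigma}H^1(G_v,V/V_v^+)\Bigr)+\sum_{v\in\Sigma}h^0(G_v,V/V_v^+).
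$$
This is the dimension of $H^1$ of Nekov\'a\v r's Selmer complex for the conditions $V_v^+$.

\begin{lemma}\label{parcont}
Let $Q$ be a finite set of trivial ultraprimes. Let $\rho_a\to\rho$ be symplectic representations over $\cO$, unramified outside $S\cup Q_a$, with stable Lagrangians at the places of $\Sigma\cup Q_a$. Suppose that those at $v\in\Sigma$ converge to $V_v^+$. Then $h(\rho_a)\equiv h(\rho)\bmod2$ for almost all $a$.
\end{lemma}

\begin{proof}
Let $C_a$ be the Selmer complex of $\rho_a$ over $\cO$, with the zero condition at the remaining places of $S$. It has a skew-symmetric pairing of degree 3 \cite[Ch.~6]{Ne}. The failure of this pairing to be perfect comes from those remaining places, including the real ones, so it is killed by a power of 2 independent of $a$.

Let $R$ be the ultrapower of $\cO$ with 2 inverted. It is a valuation ring with residue field $E$. The cohomology of $C_a$ has a bounded number of generators, so the ultraproduct of the $C_a$ gives a perfect, skew-self-dual complex over $R$. Its special fibre has $H^0=0$. It is therefore represented by an alternating matrix in degrees 1 and 2, and $h^1$ has the same parity on the two fibres.

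On the generic fibre $h^1=h(\rho_a)$ for almost all $a$. On the special fibre $h^1$ is given by the formula for $h$, with $\bH^1$ and $\Sigma\cup Q$ in place of $H^1$ and $\Sigma$. Each $q\in Q$ adds $n$ to the sum of the $h^0$. It also replaces the unramified Lagrangian $V\oplus0$ of the quadratic space $\bH^1(q,V)$ by $V_q^+\oplus V_q^+$, which meets it in codimension $n$. Global classes form a Lagrangian in the sum of the local spaces, so this changes the dimension of the kernel by $n$ modulo 2. The two changes cancel.
\end{proof}

\section{Perturbing the Tate module}\label{s:def}

We now construct symplectic representations that are close to a given one, have large image, and have prescribed local behaviour.

\subsection{An approximation theorem}

\begin{definition}
A {\em chart} for $\rho$ at $v$ is a sequence of maps
$$
 \varphi_a(x)=(1+2^a\Psi_a(x))\,\rho|_{G_v}\qquad(a\gg0)
$$
from a fixed ball about 0 in some $E^k$ to symplectic representations of $G_v$. We require that the values of $\Psi_a$ on a finite set of generators of $G_v$ are power series that converge in the Gauss norm as $a\to\infty$. Their limit $\Psi$ has values in $Z^1(G_v,\g)$.

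The {\em centre} of the chart is $z_v=\Psi(0)$. Its {\em tangent space} $Z_v$ is the image of $d\Psi(0)$, and is required to contain the coboundaries. Its {\em excess} is $e_v=\dim Z_v-\dim\g$.
\end{definition}

A smooth family through $\rho|_{G_v}$ that is stable under conjugation gives a chart with centre 0, by scaling its parameters by $2^a$. At a real place we always use the conjugates of $\rho|_{G_v}$, so that $e_v=-n^2$. At an odd place with $H^2(G_v,\g)=0$, the family of all deformations has $e_v=0$.

Say that a representation of $G_q$ is of {\em Tate type} if it is tame, $\sigma_q$ acts as $1+b\xi^2$, and $\Fr_q\xi=\Nq\cdot\xi$, for some $b\in E$ and $\xi\ne0$.

\begin{example}\label{tatechart}
Let $q$ be a trivial ultraprime, let $B\in\g$ have kernel $E\xi$, and let $b\in E$. Choose an integral cocharacter $\mu$ of $\GSp_{2n}$ such that $\mu(t)$ has multiplier $t$ and $\mu(t)\xi=t\xi$. For $(h,B',b')$ near $(1,B,b)$, with $h\in\Sp(V)$ and $B'\xi=0$, put
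$$
 \Fr_{q_a}\mapsto h\,\mu(\Nq_a)\exp(2^aB')\,h^{-1},\qquad \sigma_{q_a}\mapsto1+2^ab'(h\xi)^2 .
$$
This is a chart of representations of Tate type, with centre $(B,b\xi^2)\in\g\oplus\g$. Differentiating shows that its excess is 0. If $b=0$ its tangent space is $(\xi^2)^\perp\oplus E\xi^2$. If $b\neq0$, a tangent vector that moves $B$ by $\dot B$ and $\xi$ by $\dot\xi$ satisfies $\dot B\xi+B\dot\xi=0$.
\end{example}

\begin{theorem}\label{approx}
Let $\rho$ be a symplectic representation, unramified outside $S$, with image $\Gamma_\rho$. Suppose that $\rho(g_0)$ is a scalar of infinite order for some $g_0\in G_F$. Choose charts at all $v\in S$, such that $z_v\notin Z_v$ for some $v$ and
$$
 \sum_{v\in S}e_v\ge h^1(\Gamma_\rho,\g).
$$
Then there are a finite set $Q$ of trivial ultraprimes and symplectic representations $\rho_a\to\rho$ over $\cO$, such that for almost all $a$:
\begin{enumerate}
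\item for $v\in S$, $\rho_a|_{G_v}$ is conjugate to $\varphi_a(x_a)$ by elements tending to 1, and $x_a\to0$;
\item $\rho_a$ is of Tate type at $Q_a$ and unramified outside $S\cup Q_a$;
\item the image of $\rho_a$ contains an open subgroup of $\Sp_{2n}(\cO)$.
\end{enumerate}
\end{theorem}

We first solve the problem to first order.

\begin{lemma}\label{doubling}
There are a finite set $Q$ of trivial ultraprimes and a class $z\in\bH^1(\g)$ that restricts to the class of $z_v$ for $v\in S$, such that for $q\in Q$
$$
 z(\sigma_q)=b_q\xi_q^2\ne0,\qquad \ker z(\Fr_q)=E\xi_q.
$$
Moreover the $z(\sigma_q)$ span $\g$ over $\Q_2$, and the $\xi_q$ include $2n+1$ vectors in general position.
\end{lemma}

\begin{proof}
The element $g_0$ acts trivially on $\g$ and by $\eps(g_0)\neq1$ on $\g(1)$. So a non-zero $\phi\in H^1(G_{F,S},\g(1))$ is non-zero on some commutator $[g_0,h]$ with $h\in\ker\rho$. On the other hand, every cocycle with values in $\g_\cO/2^a$ vanishes on these commutators. Since the $\xi^2$ span $\g$, there are such commutators $h_1,\dots,h_k$ and non-zero $N_j=b_j\xi_j^2$ with
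\begin{equation}\label{recip}
 \sum_{v\in S}\langle z_v,\phi\rangle=\sum_j\langle N_j,\phi(h_j)\rangle\quad\text{for all }\phi.
\end{equation}
Adding terms with $h_j=1$, we arrange the last sentence of the lemma for the $N_j$ and $\xi_j$. Let $\g^*$ be the Tate dual of $\g_\cO$. After multiplying the $z_v$ and $N_j$ by a power of 2, they are integral and \eqref{recip} holds for all $\phi\in H^1(G_{F,S},\g^*/2^a)$ and all $a$.

Choose $e\ge1$ with $2^e\g_\cO\subseteq(1-\eps(g_0))\sum\Z_2N_j$, put $u=1+2^e$, and choose $B_j\in2^e\g_\cO$ with kernel $E\xi_j$.

Fix $a$. Let $K_a$ be the field cut out by $\rho\bmod2^{2a}$. For a set of primes $T$, let $L_T$ be the maximal abelian extension of $K_a$ of exponent $2^a$ unramified outside $S\cup T$. We construct disjoint sets of primes $T_i=\{q_{i1},\dots,q_{ik}\}$, with $\Fr_{ij}=h_j$ on $L_\emptyset$, and classes $z_i\in H^1(G_{F,S\cup T_i},\g_\cO/2^a)$. These restrict to the $z_v$ and have $z_i(\sigma_{ij})=N_j$. Writing $A_{ij}=z_i(\Fr_{ij})$, we also require that for $i<l$
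\begin{equation}\label{links}
 z_l(\Fr_{ij})=uA_{ij}-B_j,\qquad z_i(\Fr_{lj})=u^{-1}(A_{ij}+B_j).
\end{equation}
We normalise $\sigma$ so that the local pairing at these primes is $\langle z(\Fr),\phi(\sigma)\rangle-\langle z(\sigma),\phi(\Fr)\rangle$. Then $z_1$ exists by \eqref{recip} and Poitou--Tate duality.

Suppose that the first $l-1$ pairs are given. Write the right sides of \eqref{links} as $A_{ij}+C_{ij}$ and $A_{ij}+C'_{ij}$, so that $C_{ij},C'_{ij}\in2^e\g_\cO$. There are elements $t_{ij}$ of the normal subgroup generated by inertia at $T_i$ such that
$$
 z_i(t_{ij})=C'_{ij},\qquad
 \sum_j\langle N_j,\phi(t_{ij})\rangle=\sum_j\langle C_{ij},\phi(\sigma_{ij})\rangle
$$
for all cocycles $\phi$ with values in $\g^*/2^a$. Indeed, write $C_{ij'}=\sum_jc_{j'j}N_j$ with $c_{j'j}\in(1-\eps(g_0))\Z_2$. Then $t_{ij}=\prod_{j'}\sigma_{ij'}^{c_{j'j}}$ satisfies the second equation. To obtain the first, correct it by powers of $g_0\sigma_{ij'}g_0^{-1}\sigma_{ij'}^{-\eps(g_0)}$. On this element $\phi$ vanishes and $z_i$ equals $(1-\eps(g_0))N_{j'}$.

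The fields $L_{T_i}$ are linearly disjoint over $L_\emptyset$. So we can choose $q_{lj}$ with $\Fr_{lj}=\Fr_{ij}t_{ij}$ on $L_{T_i}$ for every $i<l$. This gives the second equation of \eqref{links}. By duality, a class $z_l$ satisfying the first one exists provided that
$$
 \sum_{v\in S}\langle z_v,\phi\rangle+\sum_{i<l}\sum_j\langle A_{ij}+C_{ij},\phi(\sigma_{ij})\rangle=\sum_j\langle N_j,\phi(\Fr_{lj})\rangle
$$
for all $\phi$ unramified outside $S\cup\bigcup_{i<l}T_i$. If $\phi$ is unramified outside one $S\cup T_i$, this is the reciprocity law for $z_i$ and $\phi$. Every $\phi$ is a sum of such classes. For all of $H^1(G_{F,S},\g_\cO/2^a)$ vanishes at $T_i$, so by duality ramification at $T_i$ can be prescribed freely. This completes the construction.

There are finitely many possible tuples $(A_{ij})_j$, so two of them agree, say for $i<l$. By \eqref{links}, $uz_i-z_l$ has the value $B_j$ at both $\Fr_{ij}$ and $\Fr_{lj}$. It restricts to $2^ez_v$ on $S$. Take $Q_a=T_i\cup T_l$, pass to the limit and rescale.
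\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
Take $Q$ and $z$ from the lemma, and use the charts of Example \ref{tatechart} centred at $z$. The tangent spaces of all the charts define a Selmer group $\mathcal S\subseteq\bH^1(\g)$ and its dual $\mathcal S^\perp\subseteq\bH^1(\g(1))$, with
$$
 \dim\mathcal S-\dim\mathcal S^\perp=h^0(F,\g)+\textstyle\sum e_v.
$$

{\em Step 1: we can enlarge $Q$ so that $\mathcal S^\perp=0$.}
Suppose that $0\neq\phi\in\mathcal S^\perp$. The space
$\mathcal B=Ez+[H^0(F,\g),z]+H^1(\Gamma_\rho,\g)$
has dimension at most $\dim\mathcal S$, and $z\notin\mathcal S$. So there is $\psi\in\mathcal S\setminus\mathcal B$. Let $H=\ker\rho\subseteq\Gamma$. We claim that there are $h\in H$ and $\xi\in V$ with $z(h)\xi=0$ and $\langle\xi,\psi(h)\xi\rangle\neq0$.

Suppose not. Since $z(H)$ is open in $\g$, we get $\psi=\vartheta\circ z$ on $H$, where $\vartheta:\g\to\g$ is $\Q_2$-linear and equivariant, and $\langle\xi,\vartheta(B)\xi\rangle=0$ whenever $B\xi=0$. After extending scalars, the Galois conjugates of $(B,\xi)$ become independent variables. This shows that $\vartheta$ is $E$-linear.

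The transpose of $\vartheta$ sends $\xi^2$ into $\xi\cdot V\subset\Sym^2V$. The quotient by $\xi$ is regular on $V\setminus0$ and homogeneous of degree one, hence linear. Therefore $\vartheta(B)=BL+L^\dagger B$ for an equivariant $L\in\End(V)$, where $\dagger$ denotes the symplectic adjoint.

At a prime $q$ from Lemma \ref{doubling}, the class $\psi$ moves $B=z(\Fr_q)$ by $\vartheta(B)$ and $\xi_q$ by $L^\dagger\xi_q$. As $\psi\in\mathcal S$, we get $B(L+L^\dagger)\xi_q=0$. So each $\xi_q$ is an eigenvector of $L+L^\dagger$, which must be a scalar. Then $L\in E+H^0(F,\g)$ and $\psi\in\mathcal B$. This contradiction proves the claim.

Consider the $\Q_2$-span of $(z,\psi,\phi)(H)$. By the action of $g_0$, it is the direct sum of the spans of $(z,\psi)(H)$ and of $\phi(H)\neq0$. The pairs consisting of a point of this span and a non-zero $\xi$ killed by its first coordinate form a vector bundle over $V\setminus0$. This is irreducible, so there are $h$ and $\xi$ satisfying the three open conditions
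$$
 \ker z(h)=E\xi,\qquad \langle\xi,\psi(h)\xi\rangle\ne0,\qquad\langle\xi,\phi(h)\xi\rangle\neq0.
$$
Add an ultraprime with Frobenius $h$, with the chart centred at $(z(h),0)$. By reciprocity with $\phi$, every class in the new Selmer group is unramified there. The class $\psi$ does not belong to the new group. So $\dim\mathcal S$ and $\dim\mathcal S^\perp$ both drop. Repeat until $\mathcal S^\perp=0$.

{\em Step 2: successive approximation.}
Conjugate and rescale the charts, shifting $a$ by a constant, so that they are integral and centred at the restrictions of one integral cocycle $z$. Since $\mathcal S^\perp=0$, duality gives a constant $c$ with the following property. For each $j$ and almost all $a$, with $G=G_{F,S\cup Q_a}$, multiplication by $2^c$ kills
\begin{itemize}
\item[(i)] the everywhere locally trivial classes in $H^2(G,\g_\cO/2^j)$;
\item[(ii)] the quotient of $\bigoplus_vZ^1(G_v,\g_\cO/2^j)$ by global cocycles and the images of the $d\Psi(0)$.
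\end{itemize}
Take $j=2c+1$. Suppose that $\rho'$ is a symplectic representation of $G$ modulo $2^M$, with $M\ge a+j+2c$, which locally equals $\varphi_a(x_v)$ with $x_v\equiv0\bmod2^j$. The obstruction to lifting it modulo $2^{M+j}$ is locally trivial. So by (i), $\rho'\bmod2^{M-c}$ lifts modulo $2^{M-c+j}$.

This lift differs from the $\varphi_a(x_v)$ by $2^{M-c}$ times local cocycles. By (ii), we can remove the difference modulo $2^{M-2c+j}=2^{M+1}$. To do so we change the lift by $2^{M-2c}$ times a global cocycle, and the $x_v$ by multiples of $2^{M-2c-a}$. The process therefore converges.

For any fixed large $b$ and almost all $a$, we can start it from $(1+2^az)\rho$ with $M=a+b$. This gives (1) and (2). Finally, $2^{-a}\log\rho_a(\sigma_{q_a})\to z(\sigma_q)$. These limits span $\g$ over $\Q_2$, which gives (3).
\end{proof}

\subsection{Application to abelian varieties}

\begin{notation}\label{setup}
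Let $F$ be totally real and $A/F$ principally polarised of dimension $g\geq1$. Suppose that $A$ acquires ordinary semistable reduction over an abelian extension of $F_v$ for each $v\mid2$. Put $t=g+1$. Choose $k$ large in terms of $g$ and $[F:\Q]$, with $n=g+k\equiv3\bmod4$, and a prime $\ell\equiv7\bmod8$ with $\ell>4n^2$.

By weak approximation on Weierstrass coefficients, choose elliptic curves $E_1,\dots,E_k$ over $F$, one after another, so that $A'=A\times\prod E_i$ has the following properties.
\begin{enumerate}
\item Each $E_i$ has good ordinary reduction above 2.
\item At the places above $\ell$ and the odd bad places of $A$, the monodromy of $A'$ has rank $t$. At any other odd place at most one factor has bad reduction.
\item Each $E_i$ has Kodaira type $\mathrm I_1$ at an odd place where the other factors are good.
\item $E_k$ has type II at a place prime to 6 where the other factors are good, and it has totally negative discriminant.
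\end{enumerate}
Let $\rho_0:G_F\to\GSp_{2n}(\Z_2)$ be the Tate module of $A'$, and $S$ the set of bad places and places above 2 and $\infty$.

For $v\mid2$ let $V_v^+$ be the Lagrangian on which an open subgroup of $I_v$ acts by $\eps$. It is semisimple with abelian image. So $I_v$ acts on it through characters $\theta_j\eps$, with $\theta_j$ of finite order.
\end{notation}

\begin{proposition}\label{perturb}
(a) Theorem \ref{approx} applies to $\rho_0$ over $\Z_2$. It yields representations $\rho_1$, arbitrarily close to $\rho_0$, with open image in $\GSp_{2n}(\Z_2)$.

(b) For a suitable $\cO$, it applies again to each such $\rho_1$. It yields regular ordinary representations $\rho_2$, arbitrarily close to $\rho_1$, with the same characters $\theta_j$ as $\rho_0$ and with all $k_j$ odd. They are of Tate type at the auxiliary primes of both steps.

In both steps the Lagrangians at $v\mid2$ converge.
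\end{proposition}

\begin{proof}
At the odd places of $S$ we use all deformations, as Lemma \ref{locconst} allows.

(a) The scalar $\rho_0(g_0)$ exists by \cite{Bo}. The Lie algebra of the image acts semisimply, by Faltings, and contains $\prod\mathfrak{sl}(V_2E_i)$, by (3). So $H^1(\Gamma_{\rho_0},\g)$ embeds in the space of maps from the centre of this Lie algebra to its invariants in $\g$. Both have dimension at most $(2g)^2$, so $h^1(\Gamma_{\rho_0},\g)\le(2g)^4$.

Fix $v\mid2$ and put $f=[F_v:\Q_2]$. Let $\p\subset\g$ be the stabiliser of $V^+$. Its Levi quotient is $\fl=\End V^+$ and its radical is $\fu=(\Sym^2V^+)(-1)$. We have $H^2(G_v,\fl)=0=H^0(G_v,\g/\p)$.

Write $V^+=V_1\oplus\dots\oplus V_r$, where the summands are multiplicity-free over $\bar\Q_2$ and $k$ of them are the lines coming from the $E_i$. Let $X$ be the character group of the potential toric part. We take the toric summands to come from a decomposition of $X\otimes\Q$ into irreducibles that is orthogonal for the monodromy pairing. This is possible as the pairing is positive definite. Let $\fn\subset\fl$ consist of the strictly upper triangular block matrices.

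Let $\mathcal M$ be the family of block upper triangular deformations of $V^+$ whose $i$-th diagonal block is $V_i$, twisted by $\eps^{s_i}$ with $s_i\in2\Z_2$ and by an unramified character with values in $\Aut_{G_v}(V_i)$. It is smooth, because $H^2(G_v,\fn)=0$.

By weights, $H^2(G_v,\fu)$ is the space of invariant symmetric forms on $X\otimes\Q_2$. The connecting map $H^1(G_v,\fl)\to H^2(G_v,\fu)$ sends the unramified class of an invariant $Y\in\fl$ to a fixed non-zero multiple of $Y\beta+\beta Y^{\mathsf T}$, where $\beta$ is the monodromy pairing. As $\beta$ is block diagonal and non-degenerate, the unramified tangent vectors of $\mathcal M$ already map onto $H^2(G_v,\fu)$.

It follows that the deformations of $\rho_0|_{G_v}$ preserving $V^+$ form a smooth family, whose map to the deformations of $V^+$ is transverse to $\mathcal M$. It also follows that there is $z_v\in Z^1(G_v,\p)$ whose image $\bar z$ is tangent to $\mathcal M$ with any prescribed coordinates $s_i(\bar z)$. We take these to be distinct, with all sums $s_i(\bar z)+s_j(\bar z)$ non-zero.

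Let $\lambda$ parametrise $\mathcal M$ by a ball in its tangent space. Consider the representations
$$
 h\,\lambda(2^a(\bar z+x))\,h^{-1},\qquad h\in\Aut_{G_v}(V^+)\text{ near }1,\quad s_1(x)=0.
$$
Take all their lifts preserving $V^+$, and conjugate these by $\exp(2^a\g_{\Z_2})$. By transversality and the implicit function theorem, this gives a chart with centre $z_v$. The exponent $s_1$ is constant and non-zero on the chart, so $z_v\notin Z_v$.

In $H^1(G_v,\fl)$, the vectors $x$ span a space of dimension $f\dim\fn+h^0(\fn)+n+r-1$. Varying $h$ adds at least $h^0(\fn)$ lower triangular directions, since the $s_i(\bar z)$ are distinct. Also $h^0(\fl)=2h^0(\fn)+n$. By the local Euler characteristic formula, lifting to $\p$ adds $f\dim\fu$ to the excess. Hence
$$
 e_v\ge f(\dim\fn+\dim\fu)+r-1\ge f(n^2-g^2)+k-1.
$$
So $\sum_{v\in S} e_v\ge k-1-g^2[F:\Q]$, which exceeds $(2g)^4$ for large $k$.

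(b) Over a fixed $\cO$, the representation $\rho_1|_{G_v}$ is triangular for $v\mid2$. Inertia acts on $V^+$ by characters $\theta_j\eps^{1+s}$, with $s\in2\Z_2$ small. By the choice of $\bar z$, the $2n$ diagonal characters are distinct and no ratio of two of them is $\eps$.

So the deformations with values in a Borel subgroup form a smooth family over the deformations of the diagonal. We fix the inertial characters to be $\theta_j\eps^{k_j}$. Here the $k_j$ are odd integers, depending on $a$, with the required gaps and with $k_j\equiv1+s+2^a\bmod2^{2a}$. After allowing conjugation, we get a chart with $z_v\notin Z_v$ and $e_v=fn^2$.

At the auxiliary primes of (a) we use the family of representations of Tate type. Its excess is at least 0, since the rank of a derivative cannot drop at nearby points. Thus $\sum e_v\geq0=h^1(\Gamma_{\rho_1},\g)$.
\end{proof}

\section{Potential automorphy}

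The residual representation of $\rho_2$ is reducible and otherwise almost arbitrary, so the usual lifting theorems do not apply. We use congruences modulo a large power of 2 instead. Throughout this section $d=2n$, and $\cG_d$ is the group of \cite[\S2.1]{CHT} that describes conjugate self-dual representations.

\subsection{A lifting theorem for close representations}

\begin{proposition}\label{lifting}
For every $c$ there is $\nu$ with the following property. Let $L$ be a CM field, Galois over $F$. Let $r,r':G_{L^+}\to\cG_d(\cO)$ be finitely ramified, with multiplier $\eps^{1-d}$, and congruent modulo $2^\nu$. Suppose that:
\begin{enumerate}
\item for some $\gamma$ in the commutator subgroup of $G_L$, the reduction of $r(\gamma)$ has a simple eigenvalue, and the $r(G_L)$-conjugates of the corresponding idempotent span a lattice containing $2^cM_d(\cO)$;
\item for some $g_0\in G_L$, $r(g_0)$ is scalar modulo $2^\nu$ and $\eps(g_0)\not\equiv1\bmod2^{c+1}$;
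\item at each odd place, $r$ and $r'$ have monodromy of the same Jordan type;
\item above 2, $r$ is upper triangular, and an open subgroup of inertia acts on the diagonal by $\eps^{a_1},\dots,\eps^{a_d}$, for integers with $a_i\ge a_{i+1}+2$;
\item $r'$ is automorphic of weight 0, and a twist of Steinberg above 2.
\end{enumerate}
Then $r$ is automorphic over $LL'$ for some totally real Galois extension $L'/F$.
\end{proposition}

\begin{proof}
We are free to make soluble totally real base changes with prescribed completions, disjoint from the field cut out by $r$ and $\eps$ modulo $2^\nu$ \cite[Lemma 4.1.2]{CHT}. So we may assume that $L/L^+$ is unramified at all finite places and that $[L^+:\Q]$ is even. We may also assume that the set $S$ of ramified places and places above 2 splits in $L$, and that inertia acts unipotently at the odd ones.

{\em Step 1: local spaces.}
For odd $v\in S$, let $\cW_v$ be the space of unipotently ramified liftings with the Jordan type in (3). It is smooth of dimension $d^2$. By purity it contains all liftings near $r'_v$.

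For $v\mid2$, let $\cW_v$ be the space of liftings with a stable full flag, such that the diagonal characters $\chi_i$ are distinct on every open subgroup of inertia and $H^2(G_v,\fb)=0$. Here $\fb$ is the Borel subalgebra. This space is smooth of dimension $d^2+[L_v^+:\Q_2]d(d+1)/2$. Call a triangular lifting {\em generic} if all $\chi_i/\chi_j$ and $\chi_i/\eps\chi_j$ with $i\neq j$ have infinite order on inertia. Generic liftings lie in $\cW_v$, and $r_v$ is generic.

For $r'_v$ we have $\chi_i/\chi_{i+1}=\eps$, and the successive extension classes have non-zero valuation. The obstructions to deforming the $\chi_i/\chi_{i+1}$ are the cup products with these classes. Hence $H^2(G_v,\fb)=0$, and each ratio can be moved in a ramified direction. So $r'_v$ lies in a polydisc in $\cW_v$ that contains generic points.

We now join $r'_v$ to $r_v$ by a chain of families over smooth connected affinoids, with consecutive families meeting in $\cW_v$. For $v\mid2$, start with the polydisc. Contract generic points to their diagonals by conjugating with a cocharacter. Then interpolate the diagonal characters by $\chi_i^{1-x}\chi_i'^{\,x}$ with $|x|\le1$, which converges after a base change. For odd $v$, scale the unipotent part of Frobenius to 1, and interpolate the unramified twists of the Steinberg blocks in the same way. In both cases finish by conjugating along an affinoid curve in $\GL_d$.

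A continuous representation over an affinoid is trivial modulo $2^\nu$ on an open subgroup. So, after a further base change:
\begin{itemize}
\item[$(*)$] $r_v$ and $r'_v$ lie in one connected component of the part of $\cW_v$ that is congruent to $r_v$ modulo $2^\nu$, characters included.
\end{itemize}
Add to $S$ a split place that makes the level below neat. Both representations are unramified there, so $(*)$ is clear.

{\em Step 2: Taylor--Wiles primes.}
Put $W=\ad r\otimes E/\cO$. Consider the $\gamma'\in G_{L(\mu_{2^\infty})}$ with $r(\gamma')$ congruent modulo $2^\nu$ to an $r(G_L)$-conjugate of $r(\gamma)$, and their idempotents $e_{\gamma'}$. Suppose that $\phi\in H^1(G_{L^+,S},W(1))$ is killed by $2^\nu$, and that $\tr(e_{\gamma'}\phi(\gamma'))=0$ for all such $\gamma'$.

By (1), $2^c\phi$ vanishes on the kernel $H$ of $r\bmod2^\nu$ in $G_{L(\mu_{2^\infty})}$. The element $g_0$ is central in $G_L/H$, so (2) gives $2^{2c+1}\phi=0$. Thus if $\nu\geq2c+2$, the common kernel of these functionals is killed by $2^{2c+1}$.

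By the descending chain condition, finitely many $\gamma'$ define the same kernel. Let $Q$ consist of ultraprimes with these Frobenius elements. At $q\in Q$ we impose the condition of \cite[\S2.4.6]{CHT}: inertia acts by a character on the chosen eigenline of Frobenius, and trivially on its complement.

Let $R$ classify the liftings of $\bar r$ to the group $\Gamma$ of \S\ref{ss:ultra} that have the given multiplier and satisfy these conditions, together with a frame at each $v\in S$. We do not divide by conjugation. Let $R_{\rm loc}$ be the completed tensor product of the unrestricted local lifting rings at $S$.

Consider the cotangent module of $R$ over $R_{\rm loc}$ at $r$. The duality calculation of \cite[Lemma 2.3.4]{CHT} shows that it has rank
$$
 s=d^2+|Q|-[L^+:\Q]\,d(d-1)/2 .
$$
Its torsion is controlled by the dual Selmer group above, by $H^0(L^+,W(1))$, and by the real places. These are killed by $2^{2c+1}$, $2^c$ and 2 respectively. So the torsion is killed by $2^{c'}$, where $c'\ge c$ depends only on $c$. We take $\nu=2c'+2$.

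{\em Step 3: a closed embedding.}
Map $R_0=R_{\rm loc}[[x_1,\dots,x_s]]$ to $R$, sending the $x_i$ to a basis of the cotangent module modulo torsion. Let $\p_0$ be the ideal of $r$ in $R_0$. Then $R$ is generated over $R_0$ by elements $y_i$ that vanish at $r$ and satisfy
$$
 2^{c'}y_i=f_i(y),\qquad f_i\in\p_0R_0[[y]]+(y)^2.
$$
When $|\p_0|\le|2|^\nu$, the map $y\mapsto2^{-c'}f(y)$ is a contraction of the polydisc $|y|\le|2|^{c'+1}$, whatever the number of variables. So these inequalities define a region $\mathcal U$ in the generic fibre of $R$ which is a closed subspace of the ball $|\p_0|\le|2|^\nu$. It contains $r$ and $r'$.

{\em Step 4: patching.}
Take the definite unitary group for $L/L^+$ that is quasi-split at all finite places. Let $\Lambda$ be the Iwasawa algebra of a torsion-free open pro-2 subgroup of its diagonal torus at 2. It has relative dimension $d[L^+:\Q]$. We use Hida theory as in \cite[\S2]{Ger}; see also \cite[\S5]{BCGP} for $p=2$.

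Ordinary forms of a fixed neat level at $S$, localised at the residual pseudorepresentation, give a finite free $\Lambda$-module $M_0$. Its points of dominant algebraic weight are classical. By (5) and \cite[Lemma 5.6]{Ger}, $r'$ is in its support.

Let $M_a$ be the corresponding module with Taylor--Wiles level at $Q_a$, localised also at the chosen eigenvalues. It is free over $\Lambda[(\Z/2^a)^Q]$. The chosen eigenvalue is residually simple. So a local component that contributes at $q_a$ is induced from a character and an unramified representation of $\GL_{d-1}$, and it contributes a line. Hence the condition of Step 2 holds, and the coinvariants of $M_a$ have the same rank and eigensystems as $M_0$.

The limit $M_\infty$ of the $M_a$ is finite free over $\Lambda[[\Z_2^Q]]$. It is a module for $P\hat\otimes\Lambda$, where $P$ belongs to the index two subgroup of $\Gamma$ defined by $L$. The diamond operators act through $P$, as $\det\sigma_q$. So the generic fibre of its support has pure dimension $d[L^+:\Q]+|Q|$.

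Adjoin $\Lambda$ to $R$ and $R_0$, recording the characters $\chi_i$. Let $\mathcal Z\subseteq\mathcal U$ be the preimage of the support. Since $r'|_{G_L}$ is absolutely irreducible, the dimension of $\mathcal Z$ at $r'$ is
$$
 d[L^+:\Q]+|Q|+d^2(|S|+1)=s+\sum_{v\in S}\dim\cW_v .
$$
Near $r'$, the space $\mathcal Z$ lies in the product of the $\cW_v$ and an $s$-dimensional polydisc. For $v\mid2$ this follows from the identities \eqref{flag} below. That product is smooth of the same dimension, and $\mathcal Z$ is closed in the ball by Step 3. So $\mathcal Z$ contains the connected component of $r'$ in the intersection of the product with the ball.

By $(*)$, $r\in\mathcal Z$. The diamond operators are trivial at $r$, so $r$ is in the support of $M_0$. It is classical by (4), and cuspidal because it is irreducible.
\end{proof}

\subsection{A hypergeometric family}

We need an automorphic $r'$ that matches the monodromy of $\rho_2$ at every odd place. Keep Notation \ref{setup}. Let $b_1,\dots,b_d\in\Z/\ell$ be
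$$
 1,1,2,2,\dots,t,t,\ t+1,t+2,\dots,d-t-1,
$$
followed by minus their sum. Only $1\in(\Z/\ell)^\times$ preserves this multiset, since a multiplier that does so fixes the sum of the repeated entries.

Let $\cH$ be the hypergeometric sheaf on $U=\mathbb P^1\setminus\{0,1,\infty\}$ over $\Q(\zeta_\ell)$ with stalks
$$
 \cH_x=H^{d-1}_c\Bigl(\{x_1\cdots x_d=x\},\ \bigotimes_j\mathcal L^{b_j}(1-x_j)\Bigr),
$$
where $\mathcal L$ is the Kummer sheaf of order $\ell$. By \cite[Ch.~8]{Ka} it has rank $d$, is pure of weight $d-1$, and is lisse and tame away from $\ell$ and the coefficient prime. Its local monodromy is a regular unipotent $u$ at 0 and a transvection $\tau$ at 1. At $\infty$ it has eigenvalues $\zeta_\ell^{b_j}$, with one Jordan block for each distinct value.

The stalks form weakly compatible systems. Their Hodge numbers are all 1, because $u$ is regular unipotent. We use coefficients in $W=\Z_2[\zeta_\ell]$, with residue field $\kappa$.

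\begin{lemma}\label{monodromy}
The geometric monodromy group of $\cH$ is $\SL_d(W)$.
\end{lemma}

\begin{proof}
It is generated by the companion matrices of $(X-1)^d$ and $\prod(X-\zeta_\ell^{b_j})$. These polynomials are coprime modulo 2, so the reduction $G\subseteq\SL_d(\kappa)$ is absolutely irreducible \cite[\S3]{BH}.

Let $G'$ be the normal closure of $\tau$. The quotient $G/G'$ is generated by $u$, so it is a 2-group. Hence $G'$ contains the semisimple element with eigenvalues $\zeta_\ell^{b_j}$. This element has a simple eigenvalue, so Clifford theory shows that $G'$ is absolutely irreducible.

For $d>6$, an irreducible group generated by transvections in characteristic 2 is special linear or unitary over a subfield, or preserves an alternating form, or is monomial \cite{Kan}. The multiset of the $b_j$ has trivial stabiliser, and $-1$ is not a power of 2 modulo $\ell$. This excludes proper subfields and invariant forms. In the monomial case the regular unipotent $u$ would permute the $d$ lines transitively, but $d$ is not a power of 2. So $G=\SL_d(\kappa)$. Since $|\kappa|\ge8$, no proper closed subgroup of $\SL_d(W)$ maps onto it \cite{Ma}.
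\end{proof}

The Galois group of the tangential base point at 0 acts on the graded pieces for $\log u$ by $\chi,\chi\eps^{-1},\dots,\chi\eps^{1-d}$. The Hodge numbers show that $\chi$ has finite order. We twist by $\chi^{-1}$, so that $\det\cH=\eps^{n(1-d)}$. Purity and a comparison of traces give $\cH^c\cong\cH^\vee(1-d)$. So $\cH$ extends to a $\cG_d(W)$-valued representation of the fundamental group of $U$ over $\Q(\zeta_\ell)^+$. Each real point of $U$ then defines a unimodular bilinear form on $W^d$.

\begin{lemma}\label{realform}
At a real point of $(0,1)$ this form $B$ is symmetric, is split over $W[1/2]$, and is odd, in the sense that some $B(x,x)$ is a unit.
\end{lemma}

\begin{proof}
Complex conjugation inverts the loops $u$ and $\tau$, so both are self-adjoint. A non-degenerate alternating form has no self-adjoint regular nilpotent. So $B$ is symmetric, and the image of $(\log u)^n$ is a Lagrangian.

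Suppose that $B$ is alternating modulo 2, and work over $\kappa$. Write $\tau=1+c\,\xi B(\xi,\cdot)$, and let $p(X)$ be the characteristic polynomial of $u\tau$. Then
$$
 p(X)=(X-1)^d\Bigl(1-c\sum_{i\ge1}B(\xi,u^i\xi)X^{-i}\Bigr).
$$
The terms with $i$ even vanish. So the even part of $p$, which is $p+Xp'$, equals $(X-1)^d$. This is impossible, as $p$ has a repeated root other than 1.
\end{proof}

We use the following case of Rumely's Fekete--Szeg\H o theorem \cite[Thm.~0.4]{Ru}. Let $Y$ be a smooth geometrically connected affine curve over a totally real field. For each place $v$ choose a non-empty Galois-stable set $Y_v$ of points, bounded away from the cusps. At real places it is a compact real interval. At finite places it is a domain $\{|f|\le1\}$, or the set of rational points of one. At almost all places it is the set of integral points. If the capacity of this collection exceeds 1, then some algebraic point has all its conjugates in every $Y_v$. The capacity exceeds 1 when all row sums of the Green's matrix are negative.

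\begin{theorem}\label{potaut}
In Proposition \ref{perturb}, take $\rho_1$ close enough to $\rho_0$, and then $\rho_2$ close enough to $\rho_1$. Then $\rho_2$ becomes automorphic over a totally real Galois extension of $F$.
\end{theorem}

\begin{proof}
Put $L_0=F(\zeta_\ell)$, and regard $r_i=\rho_i\otimes\eps^{-n}$ as a $\cG_d$-valued representation of $G_{L_0^+}$. Enlarge the coefficients to contain $\zeta_{3\ell}$.

By (3) and (4) of Notation \ref{setup}, some commutator in $G_{L_0}$ has order 3 on $E_k[2]$ and is trivial on the 2-torsion of the other factors. So it has a simple residual eigenvalue. The corresponding rank one idempotent has a non-zero component in each of the three irreducible $\Sp(V)$-summands of $\End V$. As $\rho_1$ has open image, (1) and (2) of Proposition \ref{lifting} hold for $r_1$ with some $c$. Take the resulting $\nu$, and take $\rho_2\equiv\rho_1\bmod2^\nu$.

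At a real place, the form attached to $r_1$ is $\langle x,\rho_1(c_v)y\rangle$, where $c_v$ is complex conjugation. It is symmetric and split. It is odd, because $E_k$ has negative discriminant. Odd unimodular $W$-lattices in the same quadratic space are isometric \cite[93:16]{OM}. So by Lemma \ref{realform} this form is isometric to that of $\cH$.

After conjugating, $r_1$ and $\cH$ therefore agree in $\cG_d/\SL_d$. The elements of $\SL_d(W/2^\nu)$ that conjugate $\cH$ to $r_1$ form a finite \'etale cover $Y\to U$ over $L_0^+$. It is geometrically connected by Lemma \ref{monodromy}. It has real points over $(0,1)$ at every real place, since an isometry has determinant $\pm1$ and can be corrected by a reflection.

By Lemma \ref{locconst}, the monodromy of $\rho_2$ at each odd place has square zero and rank 0, 1 or $t$. The rank is $t$ above $\ell$. We define $Y_v$ by the following conditions on the coordinate $x$, where $0<\delta'<\delta$ are small:
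$$
\begin{array}{|l|l|l|}
\hline
\text{place }v&\text{condition}&\text{monodromy of }\cH_x\text{ at }v\\ \hline
v\mid2&\delta'\le|x|\le\delta&\text{regular}\\
\text{rank }0&|x|=|1-x|=1&0\\
\text{rank }1&\delta'\le|1-x|\le\delta&\text{rank }1\\
\text{rank }t&\delta'\le|1/x|\le\delta&\text{square zero, rank }t\\ \hline
\end{array}
$$
The first row refers to the 3-adic member of the compatible system.

The middle two rows hold by tameness. For the other two, let $p$ be the coefficient prime. The cover trivialising $\cH$ modulo $p$ is geometrically Kummer on a small punctured disc about the cusp. So are all pro-$p$ covers of such a disc \cite[\S6.3]{Be}. On that disc the monodromy of the stalk is therefore $N_0+eN_1$. Here $N_1$ is the geometric monodromy operator, $e$ is the valuation of the local parameter, and $N_0$ is a fixed nilpotent commuting with the local monodromy. As the local monodromy is a regular element, $N_0+eN_1$ has the type of $N_1$ for large $e$. This fixes $\delta$.

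At real places take real intervals. Also choose finitely many large places of $F$, split in $L_0$, whose Frobenius elements meet every conjugacy class of $\rho_1(G_{L_0})\bmod2^\nu$. Above them take rational integral points, which exist by the Weil bounds.

Each of the points 0, 1 and $\infty$ is approached at some place. As $\delta'\to0$, the Robin constant of each cusp at that place is a positive multiple of $\log\delta'$, up to a constant. So the diagonal entries of the Green's matrix tend to $-\infty$, while the other entries do not increase. Rumely's theorem now gives a point of $Y$ over a totally real Galois extension $L^+/F$, satisfying the table. Passing to $L=L^+L_0$ does not change the image of $\rho_1$ modulo $2^\nu$.

The stalk $r'$ at this point is congruent to $r_2$ modulo $2^\nu$, so it is irreducible. It belongs to a pure, regular, totally odd, polarised weakly compatible system. By \cite[Thm.~2.1]{PT}, it becomes automorphic after enlarging $L$, keeping $L/F$ Galois and the image modulo $2^\nu$ unchanged. The table gives (3) and (5) of Proposition \ref{lifting}. So $r_2$ is automorphic over a CM field Galois over $F$. It descends to the totally real subfield by \cite[Lemma 2.2.2]{BLGGT}.
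\end{proof}

\section{Parity for automorphic representations}\label{s:aut}

In this section $n\equiv3\bmod4$. Until the last paragraph, $\rho$ is regular ordinary and automorphic over the totally real field $F$. We write $\pi$ for the corresponding self-dual cuspidal representation of $\GL_{2n}$.

\subsection{Definite orthogonal groups}

For $m=n$ and $m=n+1$ we have $m\equiv0,3\bmod4$. So there is a group $\SO_{2m+1}$ over $F$ that is compact at infinity and split at all finite places.

We recall the multiplicity formula \cite{Ar,Ta}; see also \cite[Ch.~8]{CL}. Each automorphic representation has a parameter $\psi=\boxplus\,\pi_i[d_i]$, and hence a semisimple Galois representation of dimension $2m$. A product $\bigotimes\Pi_v$ of members of the local packets is automorphic exactly when $\prod_v\langle\cdot,\Pi_v\rangle$ is Arthur's character $\varepsilon_\psi$.

For $\psi=\pi$ there is no condition. For $\psi=\pi\boxplus\sigma$ with $\sigma$ of dimension 2, let $s$ act by 1 on $\pi$ and by $-1$ on $\sigma$. The condition is then
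\begin{equation}\label{amf}
 \prod_v\langle s,\Pi_v\rangle=\begin{cases}1&\text{if $\sigma$ is cuspidal,}\\ w(\rho)&\text{if }\sigma=1[2].\end{cases}
\end{equation}
We fix the weight so that $\sigma$ has the infinitesimal character of $1[2]$. The archimedean factors are then the same in both cases.

Let $\mathcal P$ be the parabolic subgroup with Levi factor $\GL_1^n\times\SO_{2(m-n)+1}$. Above 2 we use the level consisting of elements that, modulo $2^j$, lie in $\mathcal P$ and have trivial orthogonal component. It acts through the characters $\theta_1,\dots,\theta_n$. {\em Ordinary forms} are those on which the normalised operator $U_2$, for a strictly dominant central element of the Levi factor, is invertible. We always take a neat tame level and localise at a residual pseudorepresentation, so that $P$ acts.

The Galois representation of an ordinary eigenform has a stable partial flag at each $v\mid2$. The first $n$ and last $n$ graded pieces are characters, with the same restrictions to inertia as for $\rho$. This follows from local--global compatibility and weak admissibility, as in \cite[Thm.~2.4]{Th1}.

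Fix $g\in I_v$ with all $\theta_j(g)=1$ and $\eps(g)$ of infinite order. Let $p'$ and $p''$ be the characteristic polynomials of $g$ on a step of the flag and on the quotient. Their coefficients lie in $P$, and
\begin{equation}\label{flag}
 p'(g)\,y\,p''(g)=0\qquad\text{for all }y\in G_v.
\end{equation}
For semisimple representations this is a condition on traces. So it passes to limits and Zariski closures, and then to subquotients. When $p'$ and $p''$ are coprime, it says that $\ker p'(g)$ is $G_v$-stable.

\subsection{Root number $-1$}

\begin{theorem}\label{eis}
Suppose that $\rho$ has Zariski dense image in $\GSp_{2n}$, and that its monodromy has rank one at an odd place $v_0$. If $w(\rho)=-1$, then $\Sel(\rho)\ne0$ or $\Sel(\rho(-1))\ne0$.
\end{theorem}

We work on $\SO_{2n+3}$, and begin with two lemmas. Write $\phi_v$ for the local parameter of $\pi$, which is tempered.

\begin{lemma}\label{endoscopic}
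If the Galois representation of a parameter $\psi$ contains $\rho$, then $\psi=\pi\boxplus\sigma$, where $\sigma$ is cuspidal or $\sigma=\eta[2]$ with $\eta^2=1$.
\end{lemma}

\begin{proof}
Since $\rho$ is irreducible, the only other possibility is that $\psi$ is cuspidal on $\GL_{2n+2}$. Consider the sum of the compatible systems of $\psi$ and $\pi$. By Serre's theorem, the weights of a maximal torus of its monodromy group do not depend on the coefficient prime. At 2 we see that the weights of $\psi$ are those of $\pi$, which are extremal, and two more. The last two are trivial on the torus of $\Sp_{2n}$, and are distinct by regularity.

At some prime the representation of $\psi$ is irreducible \cite[Thm.~1.7]{PT}. Its extremal weights then form one orbit under the normaliser of the torus. That normaliser preserves the weights of $\pi$. So the two extra weights lie in the convex hull of the weights of $\pi$. But only one point of that hull is trivial on the torus of $\Sp_{2n}$.
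\end{proof}

\begin{lemma}\label{test}
Let $v$ be an odd place, and let $e=1$, or $e=\pm1$ if $v=v_0$. The local packet of $\pi\boxplus1[2]$ has a member $\Pi_v$ with $\langle s,\Pi_v\rangle=e$ and the following property. For every small level, some Hecke operator $h_v$ acts as the identity on the fixed vectors of $\Pi_v$, and kills all members with sign $-e$ of all tempered packets $\phi_v\oplus\sigma_v$.
\end{lemma}

\begin{proof}
Let $A_\pm$ be the sums of the members with sign $\pm1$ of the packet of $\phi_v\oplus1[2]$. Define $L_\pm$ in the same way for $\phi_v\oplus\St$. Let $I$ be the sum of the induced representations $|\cdot|^{1/2}\rtimes\pi'$, with $\pi'$ in the packet of $\phi_v$.

The trivial and Steinberg representations of $\mathrm{PGL}_2$ add up to an induced representation, and transfer commutes with induction. So the stable and endoscopic character identities \cite[Thm.~2.2.1]{Ar} give
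$$
 (A_+-A_-)+(L_++L_-)=I=(A_++A_-)+(L_+-L_-).
$$
Thus $A_-=L_-$ and $I=A_++L_+$.

If $\sigma_v$ is not discrete, the members of its packet have sign 1 and are constituents of some $\chi\rtimes\pi'$. At a given level, only finitely many representations come from discrete $\sigma_v$.

For $e=1$ take a non-tempered constituent of $I$. It lies in $A_+$. It only has to be separated from finitely many tempered representations, so $h_v$ exists.

For $e=-1$, note that $\phi_{v_0}$ contains a twist of $\St$ exactly once. So $s$ is non-trivial in the component group modulo the centre, and $L_-\ne0$. Take $\Pi_v$ in $L_-=A_-$. It is not in $A_+$, by multiplicity one \cite{Moe}, so it is not in $I$. By cuspidal support it is then not a constituent of any $\chi\rtimes\pi'$. These induced representations form finitely many families, each finite over the Bernstein centre. So their common annihilator does not kill $\Pi_v$, and again $h_v$ exists.
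\end{proof}

\begin{proof}[Proof of Theorem \ref{eis}]
Suppose that both Selmer groups vanish. For the odd $v\in S$ choose $\Pi_v$ as in Lemma \ref{test}, with the sign at $v_0$ chosen so that \eqref{amf} holds for $\pi\boxplus1[2]$.

At $v\mid2$ the parameter $\phi_v$ is a sum of characters, so $\langle s,\cdot\rangle=1$ for every $\sigma$. The packet of $\pi\boxplus1[2]$ there consists of the constituents of a representation induced from $\mathcal P$, with the trivial representation on $\SO_3$. One of them has an ordinary vector. By the geometric lemma, $\SO_3$ acts trivially on the ordinary part of their Jacquet modules.

We obtain an ordinary form $f_0$ with Galois representation $x=\rho\oplus1\oplus\eps$. Let $M_j$ be the module of integral ordinary forms of level $2^j$ and of the tame level of $f_0$.

{\em Step 1: eigenforms near $x$ contain $\rho$.}
Let $Z$ be an irreducible component, through $x$, of the Zariski closure in $\Spec P$ of the eigenforms in all the $M_j$. Containing $\rho$ is a closed condition, so it is enough to check it on formal curves in $Z$ through $x$. Such a curve gives a semisimple representation over a field $E'((T))$. Extend this field so that the constituents are absolutely irreducible, and let $\rho'$ be the one whose reduction contains $\rho$.

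Suppose that $\dim\rho'>2n$. By Ribet's lemma, $\rho'$ has a lattice whose reduction has socle $\rho$. This reduction contains a non-split extension of $\chi$ by $\rho$, where $\chi$ is 1 or $\eps$. Apply \eqref{flag} to the step of dimension $n+2$. It shows that the extension splits on $G_v$ modulo $V_v^+$. So its class lies in $\Sel(\rho\otimes\chi^{-1})=0$, a contradiction.

So $\rho'$ is a symplectic deformation of $\rho$. By \eqref{flag} it is ordinary with the same inertial characters. If it were not constant, it would give a non-zero class in $H^1(F,\g)$. This class is de Rham because of the gaps between the $k_j$, and so it lies in $H^1_f(F,\g)$ by purity. But $H^1_f(F,\g)=0$ by \cite[Thm.~A]{NT}, which applies to automorphic representations with enormous image, at any prime. Hence $\rho'=\rho$.

{\em Step 2: a Hecke operator.}
By Step 1 and Lemma \ref{endoscopic}, there is $p\in P$ with $p(x)\ne0$ such that every eigenform with $p\ne0$ has parameter $\pi\boxplus\sigma$. We may assume that $\sigma$ is cuspidal or $1[2]$, since only finitely many $\eta$ occur. Let $h$ be an integral multiple of $p\prod_v h_v$. Then $hf_0\ne0$.

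Suppose that $\sigma$ is cuspidal. Since $w(\rho)=-1$, formula \eqref{amf} shows that the sign of the eigenform differs from that of $f_0$ at some finite place. This must be an odd place $v\in S$, so $h_v$ kills the form.

The group $C_j=\prod_{v\mid2}\SO_3(\cO_{F_v}/2^j)$ acts on $M_j$, and it fixes the forms with parameter $\pi\boxplus1[2]$. So $h$ kills the kernel of the norm map of $C_j$. The level is neat, so $M_j$ is projective over $\cO[C_j]$. Hence $f_0$ is the norm of some $f_j\in M_j$, and $hf_0=|C_j|\,hf_j$. The power of 2 in $|C_j|$ is unbounded, so $hf_0=0$. This is a contradiction.
\end{proof}

\subsection{From non-vanishing to parity}\label{ss:par}

Assume now the hypotheses of Theorem \ref{autpar} on the image and the monodromy.

Call an ultraprime $q$ {\em special} if $\rho(\Fr_q)$ has one Jordan block of size 2 with eigenvalue 1, and its other eigenvalues are distinct and different from $\pm1$. Write $e_q$ for the projection onto this block. Then $\bH^1(q,V(i))$ is a plane. It is the sum of the unramified line and the {\em transverse} line, defined by
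\begin{equation}\label{transverse}
 (\Fr_q-1)\,e_q\,z(\Fr_q)=0.
\end{equation}
For $i=0$ these are its two isotropic lines.

\begin{lemma}\label{kill}
There is a set $Q_1$ of special ultraprimes such that the Selmer groups of $V$ and $V(-1)$, with transverse conditions at $Q_1$, both vanish. Moreover $|Q_1|\equiv\dim\Sel(\rho)\bmod2$.
\end{lemma}

\begin{proof}
We add primes one at a time. Let $s$ and $s'$ be the current dimensions of the two groups. By the Greenberg--Wiles formula, the dual Selmer group in $\bH^1(V(1))$ also has dimension $s'$.

By duality, a new prime changes $s$ by exactly 1, and lowers it if some class is non-zero at the prime. This gives the congruence. A new prime changes $s'$ by at most 1. It lowers $s'$ if a class and a dual class are both non-zero there. It preserves $s'$ if a dual class is non-zero there and all classes vanish there.

Take at most one non-zero class from each of the three groups. A scalar in the image of $\rho$ acts on $V$, $V(-1)$ and $V(1)$ by different non-trivial scalars. Also $V$ is irreducible over $\Q_2$. So $\rho$ and the chosen cocycles map $\ker\eps\subset\Gamma$ onto an open subgroup of $V^r\rtimes\Sp(V)$, where $r$ is the number of classes. Hence we can make each chosen class vanish or not, as we please, at a special prime.

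Making them all non-zero, we reach $s,s'\le1$. In the same way we pass from $(s,s')=(1,1)$ to $(0,0)$, and from $(1,0)$ to $(0,0)$ or $(0,1)$. From $(0,1)$ we pass to $(1,1)$, by making the class vanish and the dual class not.
\end{proof}

If we could raise the level at $Q_1$, Theorem \ref{eis} would finish the proof. The next lemma is a substitute for level raising.

Choose a set $Q_2$ of ultraprimes, with $\rho(\Fr_q)$ regular semisimple and without eigenvalue 1, that detects every class in the group $\bH^1(\g(1))$ formed with $S\cup Q_1$. This is possible by the openness argument above. Put $Q=Q_1\cup Q_2$ and $D=n|Q|$. From now on $\F$ and $\Gamma$ are formed with $Q$, and $P$ belongs to $\F$.

Let $R$ be the complete local $E$-algebra that classifies ordinary symplectic deformations of $\rho$ to $\Gamma$ with the same inertial characters above 2. By duality its tangent space has dimension $D$ and maps onto $\bigoplus_{q\in Q_1}\bH^1(q,\g)$. Indeed, the dual Selmer group vanishes even with no condition at $Q_1$. In the Greenberg--Wiles formula the places above 2 and $\infty$ cancel, and each $q\in Q$ contributes $n$.

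For $q\in Q$, the diagonal torus gives a map from the Iwahori subgroup of $\SO_{2n+1}$ at $q_a$ onto $(\Z/2^a)^n$. Consider ordinary forms whose level at $q_a$ is the kernel of this map. Let $X_a$ be the set of eigenforms whose $n$ diamond characters are all trivial at $Q_1$, and all of order greater than 2 at $Q_2$.

\begin{lemma}\label{dense}
There is an integral closed subscheme $\cY\subseteq\Spec R$ with the following properties.
\begin{enumerate}
\item For $q\in Q_1$ we have $(\Fr_q-1)^2e_q=0$ and $\sigma_q=1+b_q(\Fr_q-1)e_q$ on $\cY$, where $b_q$ is not identically zero.
\item If $p_a\in P$ vanishes on $X_a$ for almost all $a$, then $\lim p_a$ vanishes on $\cY$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M_a$ be the quotient of the module of integral forms by the operators $(\delta^{2^a}-1)/(\delta^2-1)$, where $\delta$ runs over the standard generators of the diamond groups at $Q_2$. It is free over the corresponding quotient of $\mathcal D=\cO[[\Z_2^D]]$. So
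$$
 M=\varprojlim_j\ \bigl(\text{ultraproduct of the }M_a/\m_{\mathcal D}^jM_a\bigr)
$$
is the completion of a free $\mathcal D$-module, and is flat. The forms in $\pi$ give a quotient $M\to\cO$ on which $P$ acts through $\rho$.

Let $\T_a$ be the image of $P$ in $\End M_a$. Take the ultraproduct of the $\T_a$, divide by the elements divisible by every power of 2, and localise at $\rho$. Call the resulting local ring $(\T,\m)$, and localise $M$ accordingly. Then $\m$ is generated by the ideal of $\rho$ in $P$, and $M/\m M\ne0$. Limits of identities that hold in the $\T_a$ hold in the completion $\hat\T$. So $\hat\T$ is a quotient of $R$, and $\m$ has $D$ generators.

The characteristic polynomial of $\sigma_q$ on $M$ is $\prod_{i=1}^n(X-\delta_i)(X-\delta_i^{-1})$. Its difference from $(X-1)^{2n}$ has $n$ independent coefficients $y_{q,i}$. These $D$ elements lie in $\m$. They form a regular sequence in $\mathcal D$, and hence on $M$.

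By the depth sensitivity of the Koszul complex, the Koszul complex of $M$ on the $D$ generators of $\m$ is acyclic in positive degrees. No finiteness of $M$ is needed for this. It follows that $\operatorname{gr}_\m M=(M/\m M)[X_1,\dots,X_D]$. Hence $\hat\T=R$ is regular of dimension $D$, and each $M/\m^jM$ is a non-zero free $R/\m^j$-module.

At $q\in Q_1$ the local deformations are the commuting pairs near $(\rho(\Fr_q),1)$. They form a smooth space, as $\rho(\Fr_q)$ is regular. By the surjectivity on tangent spaces, $\Spec R$ is formally smooth over the product of these spaces modulo conjugation. So the equations in (1) define a smooth subscheme $\cY$ on which no $b_q$ vanishes identically. The $y_{q,i}$ with $q\in Q_1$ vanish on $\cY$.

For (2), put $p=(p_a)$. Let $J\subset\mathcal D$ be the augmentation ideal of the diamond groups at $Q_1$. The module $M_a/JM_a$ is torsion-free, with eigenforms $X_a$. So $pM\subseteq JM$. A power of $J$ lies in the ideal $J'$ generated by the $y_{q,i}$ with $q\in Q_1$. By freeness, a power of $p$ lies in $J'R$.
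\end{proof}

\begin{proof}[Proof of Theorem \ref{autpar}]
Suppose first that $\rho$ is automorphic over $F$ and that the theorem fails. By Lemma \ref{kill}, $(-1)^{|Q_1|}w(\rho)=-1$.

{\em Step 1: open conditions.}
Choose $p_0\in P$ with $p_0(\rho)\neq0$ such that, for every eigenform $\rho'$ with $p_0\ne0$, both $V$ and $\g$ are absolutely irreducible, and the root numbers and monodromy types at the odd places of $S$ are those of $\rho$. This is possible by Lemma \ref{locconst}. Such a $\rho'$ is cuspidal. Its weights are regular, so its image is Zariski dense.

For $q\in Q_1$ put
$$
 p_q=\tr\bigl(u_q(\sigma_q-1)\bigr)\cdot\det(1+\Fr_q)\cdot\prod_{\alpha}\bigl(\alpha(\Fr_q)-\Nq_a\bigr),
$$
where $\alpha$ runs over the short roots of $\Sp_{2n}$. By Lemma \ref{dense}(1), we can choose $u_q\in\F$ so that the limit of $p_q$ is non-zero on $\cY$.

Let $\rho'\in X_a$ be an eigenform at which $p_0\prod p_q\ne0$. For $q\in Q_1$, its monodromy at $q_a$ is non-zero and lies in a single long root space, and $-1$ is not an eigenvalue of Frobenius. So $\rho'$ is ramified of Tate type there, with root number $-1$.

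For $q\in Q_2$, its local parameter has the form $\phi\oplus\phi^\vee$. So its root number is $\det\phi(-1)$, which is 1 as $\Nq_a\equiv1\bmod2^{2a}$. The root numbers above 2 and $\infty$ depend only on the $\theta_j$ and $k_j$. Hence $w(\rho')=-1$. By Theorem \ref{eis}, $\Sel(\rho'(i))\ne0$ for $i=0$ or $i=-1$.

{\em Step 2: closed conditions.}
For $q\in Q_1$, every cocycle $z$ of $G_{q_a}$ with values in $\rho'(i)$ satisfies
\begin{equation}\label{steinberg}
 (\sigma_q-1)\,z(\Fr_q)=((\Nq_a)^i-1)\,z(\sigma_q).
\end{equation}
This is immediate for coboundaries. By purity, $H^1$ vanishes for $i=0$. For $i=-1$ it is spanned by an unramified cocycle with values in $E\xi$, for which both sides are zero.

Now regard the Selmer cocycles of $\rho'(i)$ as the solutions of a linear system. The unknowns are the values on the generators of $\F$, and a vector $x_v$ for each $v\mid2$. The equations are those imposed by the relations of $\Gamma_a$, those in \eqref{steinberg}, and
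$$
 z(g)=(g-1)x_v,\qquad p'(g)\bigl(z(y)-(y-1)x_v\bigr)=0\quad(y\in G_v).
$$
Here $g$ is as in \eqref{flag}, and $p'$ is its characteristic polynomial on $V_v^+(i)$. Coboundaries give a space of solutions of dimension $2n$.

In the limit over $\cY$, equation \eqref{steinberg} becomes $b_q$ times \eqref{transverse}. The system with \eqref{transverse} has only coboundaries as solutions at the closed point. This follows from Lemma \ref{kill}, since the local cohomology at $Q_2$ vanishes. So the same holds at the generic point of $\cY$, where the two systems are equivalent. This is witnessed by a non-zero minor, which involves finitely many relations of $\Gamma$. Each of them is a limit of relations of the $\Gamma_a$.

To express the minor by traces, replace $V$ by $\End V\cong V^{2n}$, use a basis consisting of fixed elements of $\F$, and clear the discriminant of this basis. We obtain $\Theta_{i,a}\in P$ whose limit is non-zero on $\cY$, and which vanishes at every $\rho'$ as in Step 1 with $\Sel(\rho'(i))\ne0$.

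Thus $p_0\,\Theta_{0,a}\Theta_{-1,a}\prod p_q$ vanishes on $X_a$, but its limit is non-zero on $\cY$. This contradicts Lemma \ref{dense}.

{\em Step 3: descent.}
In general, let $\rho$ be automorphic over the totally real Galois extension $F'/F$. By Solomon's induction theorem, $\mathbf1=\sum n_i\Ind_{H_i}^{\Gal(F'/F)}\mathbf1$ with each $H_i$ soluble. By soluble descent \cite[Lemma 2.2.2]{BLGGT}, $\rho$ is automorphic over the fixed field $F_i$ of $H_i$. The other hypotheses persist over $F_i$, so the theorem holds there. Finally,
$$
 \dim\Sel(\rho)=\sum n_i\dim\Sel(\rho|_{G_{F_i}}),\qquad w(\rho)=\prod w(\rho|_{G_{F_i}})^{n_i},
$$
by Frobenius reciprocity and the inductivity of global root numbers.
\end{proof}

\section{Proof of the main theorem}\label{s:end}

It remains to compare the two sides of the conjecture for $\rho_0$ and for $\rho_2$.

\begin{proof}[Proof of Theorem \ref{main}]
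Weil restriction preserves principal polarisations, Selmer ranks and global root numbers. Also $\Res_{K/F}A$ acquires ordinary semistable reduction over an abelian extension of each $F_v$ with $v\mid 2$. So we may assume that $K=F$, and adopt Notation \ref{setup}.

The 2-parity conjecture holds for elliptic curves over totally real fields with non-integral $j$-invariant \cite{DD2}, and so for each $E_i$. It therefore suffices to prove it for $A'$.

Put
$$
 \tilde w=(-1)^{n[F:\Q]}\prod_{v\mid2}\prod_{j=1}^n\theta_j(-1)\prod_{v\in S\text{ odd}}w_v(\rho_0).
$$
For $v\mid2$ let $r_v=h^0(G_v,V/V_v^+)$. This is the rank of the invariants in the character group of the potential toric part. The standard formula for the local root number reads $w_v(A')=(-1)^{r_v}\prod_j\theta_j(-1)$, and the Kummer image in $H^1(G_v,V)$ is the image of $H^1(G_v,V_v^+)$. Hence
$$
 w(A'/F)=(-1)^{\sum r_v}\,\tilde w,\qquad h(\rho_0)=\dim\X_2(A'/F)+\textstyle\sum r_v.
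$$
So we must show that $(-1)^{h(\rho_0)}=\tilde w$.

Take $\rho_1$ and $\rho_2$ from Proposition \ref{perturb}, and let $T$ be the set of auxiliary primes from both steps. Over a fixed finite extension of $E$, every representation of Tate type has a stable Lagrangian containing $\xi$. Choose $\rho_1$ so that Lemma \ref{parcont} holds for every choice of these Lagrangians. This is possible, as the lemma applies to any sequence of choices. A second application of the lemma then gives
$$
 h(\rho_2)\equiv h(\rho_1)\equiv h(\rho_0)\pmod2.
$$

We may also assume that Lemma \ref{locconst} and Theorem \ref{potaut} apply. Then $\rho_2$ is potentially automorphic, and hence pure at all finite places. It has monodromy of rank one at the places in (3) of Notation \ref{setup}. So Theorem \ref{autpar} gives
$$
 (-1)^{\dim\Sel(\rho_2)}=w(\rho_2).
$$

At $q\in T$, purity forces the representation of Tate type to be ramified. So $w_q(\rho_2)=-1$, $H^1(G_q,V)=0$ and $h^0(G_q,V/V_q^+)=1$. Above 2 we have $h^0(G_v,V/V_v^+)=0$ and $w_v(\rho_2)=\prod_j\theta_j(-1)$. At each real place the root number is $(-1)^{\sum k_j}=(-1)^n$. At the odd places of $S$ it equals that of $\rho_0$. Therefore
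$$
 h(\rho_2)=\dim\Sel(\rho_2)+|T|,\qquad w(\rho_2)=(-1)^{|T|}\,\tilde w.
$$
It follows that $(-1)^{h(\rho_0)}=(-1)^{h(\rho_2)}=\tilde w$, as required.
\end{proof}

\end{document}
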